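\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Almost every Dehn filling of a simple shadow complement\\
is determined by its volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hodgson and Masai \cite{HM} found a sparse sequence of Dehn fillings of the
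figure-eight knot complement, each of which is the only orientable hyperbolic
3-manifold of its volume. We prove that every link in a closed orientable
3-manifold is a sublink of a link for which almost all surgeries have this
property, with a power saving in the number of exceptions. The same holds for
almost all surgeries in the family of knots having a given prime projection
under the Hopf map. The main step is a rigidity theorem, which recovers
certain cusped manifolds from their volume and their holonomy variety.
\end{abstract}

\section{Introduction}

For an oriented hyperbolic 3-manifold $M$ of finite volume, the complex volume
\[ \Vol(M)+i\,\mathrm{CS}(M)\in\C/i\pi^2\Z \]
is a topological invariant. Dilogarithm formulas for it are due to Neumann
\cite{Neu} and Zickert \cite{Zic}, and Yoon \cite{Yoon} extended the latter
formula to Dehn-filled manifolds. We study the inverse problem: does this
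number identify the Dehn-filled manifold? In the families considered here its
real part almost always does.

All manifolds in this paper are connected and orientable, and hyperbolic
manifolds are complete and of finite volume. We say that $M$ is
\emph{determined by its volume} if it is hyperbolic and every hyperbolic
3-manifold of the same volume, closed or cusped, is isometric to $M$. The
isometry may reverse orientation.

\subsection{Manifolds of a given volume}

By the theory of J\o rgensen and Thurston \cite{Thu,Gro}, the number $N(v)$ of
hyperbolic 3-manifolds of volume $v$ is finite. Coverings and mutations make
it very large for special $v$; see \cite{Rub,HM,Mil}. In the censuses, however,
most volumes occur very few times \cite{HM}. To prove that $N(v)=1$ one has to
exclude every other manifold of volume $v$. For the Weeks manifold this follows
from the classification of manifolds of small volume \cite{GMM}. The closest
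earlier result to ours is the following.

\begin{thm}[\cite{HM}]
Infinitely many Dehn fillings of the figure-eight knot complement are
determined by their volume.
\end{thm}

The slopes in this theorem come from primes that are isolated among the values
of a quadratic form, so they have density zero. The proof also uses the list of
all cusped manifolds of volume $2.0298\ldots$, and such lists are available only
at the bottom of the volume spectrum. Jeon and Oh \cite{JO} applied o-minimal
counting to the fillings of a fixed one-cusped manifold. They showed that the
number of those sharing a volume grows more slowly than any power of the
filling coefficient. See also \cite{AJ}.

\subsection{Shadow complements}\label{sec:shadow}

A regular ideal octahedron, whose volume we denote by $v_8$, can be viewed as a
truncated tetrahedron with edges of length zero. Four alternate faces are the
truncation triangles, and the six ideal vertices are the edges. Its double along
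the other four faces is called a \emph{block}. A block has an annular cusp for
each edge of the tetrahedron. For each vertex it has a totally geodesic boundary
component, which is a thrice-punctured sphere, or \emph{pants}.

A \emph{shadow complement} is an oriented manifold $X$ obtained from $m$ blocks
by gluing their boundary pants isometrically in pairs. It has volume $2mv_8$,
and the blocks meet along $2m$ pants. These manifolds are also known as
fundamental shadow link complements.

\begin{thm}[{\cite[Section 3]{CT}}]\label{thm:CT}
Every compact orientable 3-manifold with empty or toral boundary is obtained by
filling some of the cusps of a shadow complement.
\end{thm}

We label each edge of each block by the cusp of $X$ that contains it. The
\emph{type} of a pants, or of a corresponding vertex, is the triple of labels of
its punctures.

\begin{defn}
A shadow complement is \emph{simple} if $m\ge2$, each type consists of three
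different labels, and the $2m$ pants have pairwise different types.
\end{defn}

\subsection{Overview}

Our main theorem (Theorem \ref{thm:main}) says that almost every closed Dehn
filling of a simple shadow complement is determined by its volume. It remains
true in much thinner families of slopes. Every shadow complement becomes simple
after drilling, and this gives the following.

\begin{thm}\label{thm:links}
Let $L_0$ be a link in a closed orientable 3-manifold. There is a link
$L\supset L_0$, say with $k$ components, such that the following hold for any
framing of $L$ and every $\epsilon>0$.
\begin{itemize}
\item[(i)] Among the surgeries on $L$ with coefficients $p_a/q_a$, where
$|p_a|,|q_a|\le H$, all but $O(H^{2k-1+\epsilon})$ are determined by their
volume.
\item[(ii)] Among the integer surgeries on $L$ with coefficients $|n_a|\le H$,
all but $O(H^{k-1+\epsilon})$ are determined by their volume.
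\end{itemize}
In both cases the proportion of exceptions is $O(H^{-1+\epsilon})$.
\end{thm}

The same proportion is obtained for surgeries on the knots in $S^3$ with a fixed
prime Hopf projection, when the knot and the slope both vary (Example
\ref{ex:hopf2}).

The proof needs no list of competing manifolds. In Section \ref{sec:simple} we
show that a cusped manifold $Y$ is isometric to a simple shadow complement $X$
if it has the same volume and its holonomy variety is related to that of $X$ by
suitable rational linear maps. Each pants of $X$ causes a logarithmic singularity
of the holonomy. This singularity forces cone structures on $Y$ to degenerate
along a sphere with three cone points, which gives a pants in $Y$. We find so
many pants that $Y$ is extremal for Miyamoto's volume inequality.

In Section \ref{sec:volume} we show that equal volumes along an algebraic family
of real filling coefficients force such a linear relation. A counting theorem of
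Habegger shows that all other coincidences of volumes are rare. This division of
the argument follows the strategy of Pila and Zannier \cite{PZ}.

\section{Simple shadow complements}\label{sec:simple}

\subsection{Holonomy varieties}\label{sec:hol}

Let $Y$ be an oriented cusped hyperbolic 3-manifold. We single out a non-empty
set of cusps, called \emph{active}, with cross-sections
$\Sigma_1,\dots,\Sigma_h$. The other cusps are always kept complete. Let
\[ V_Y=\bigoplus_j H^1(\Sigma_j;\R),\qquad \omega_Y=\sum_j\omega_j, \]
where $\omega_j$ is the cup product on $\Sigma_j$. The space $V_Y$ has a natural
rational structure. We write elements of $V_Y\otimes\C$ as $z=(z_j)=x+iy$, and
we fix norms on all vector spaces.

Subdivide the Epstein--Penner decomposition into ideal tetrahedra, allowing flat
ones. Let $G_Y$ be the variety given by the gluing equations and the
completeness equations of the inactive cusps. The logarithmic holonomy identifies
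a neighborhood of the complete solution in $G_Y$ with a complex submanifold
$\cL_Y$ of a small ball about $0$ in $V_Y\otimes\C$. The following facts are
standard \cite{Thu,NZ,PP}.
\begin{itemize}
\item[(H1)] For positively oriented bases $(\mu_j,\lambda_j)$, the manifold
$\cL_Y$ is a graph $z(\lambda_j)=u_j\tau_j(u)$, where $u_j=z(\mu_j)$. The
function $\tau_j$ is holomorphic and even in each variable, and $\im\tau_j>0$.
The manifold $\cL_Y$ is Lagrangian for $\omega_Y$. For an integral class
$\gamma$, the function $e^{z(\gamma)}$ is regular on $G_Y$.
\item[(H2)] The sum $\Vol(z)$ of the signed volumes of the tetrahedra is real
analytic, and
\[ d\Vol=-\tfrac12\,\omega_Y(x,dy),\qquad \Vol(Y)-\Vol(z)\asymp|z|^2. \]
\end{itemize}
In particular $\cL_Y$ is invariant under changing the sign of any $z_j$. After
shrinking the ball, (H1) also gives the following.
\begin{itemize}
\item[(H3)] We have $\omega_j(x_j,y_j)>0$ whenever $z\in\cL_Y$ and $z_j\neq0$.
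We have $\omega_Y(\xi,\eta)>0$ for every non-zero tangent vector $\xi+i\eta$ of
$\cL_Y$. For any unit vectors $\sigma_j\in H_1(\Sigma_j;\R)$, the functions
$z(\sigma_j)$ are holomorphic coordinates on $\cL_Y$, bi-Lipschitz uniformly in
the $\sigma_j$.
\end{itemize}

If all $s_j\in H_1(\Sigma_j;\R)$ are long, there is thus a unique point
$z(s)\in\cL_Y$ taking the value $2\pi i$ on each $s_j$. It is real analytic in
$s$, and $s$ can be recovered analytically from it. We also allow $s_j=\infty$,
meaning $z_j=0$. Put
\[ \delta_Y(s)=\Vol(Y)-\Vol(z(s)). \]
For primitive integral $s_j$, the Dehn-filled manifold $Y(s)$ has volume
$\Vol(Y)-\delta_Y(s)$. Since $x_j(s_j)=0$, the number $\omega_j(x_j,\eta)$
depends only on $\eta(s_j)$. Hence (H2) gives
\begin{equation}\label{eq:delta}
\delta_Y(s)\asymp\sum_j|s_j|^{-2},\qquad
\frac{d}{dt}\Big|_{t=1}\delta_Y(s/t)=\tfrac12\,\omega_Y(x,y)\asymp\delta_Y(s).
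\end{equation}
By (H3), replacing $s_j$ by $\infty$ changes $\delta_Y$ by $O(|s_j|^{-1})$.

\subsection{Blocks}

\begin{prop}\label{prop:drill}
Every shadow complement contains a link whose complement is a simple shadow
complement.
\end{prop}

\begin{proof}
We pass to dual tetrahedra. A shadow complement is then described by tetrahedra
glued along faces, where faces correspond to pants and edges to cusps. A block
is the double, along the truncation triangles, of a truncated dual tetrahedron
with its six long edges removed.

A 2--3 move removes one more arc from a truncated bipyramid, so it drills one
closed curve from the double. A 1--4 move removes a central ball and four arcs
joining it to the truncation triangles. Removing the ball and the first arc does
not change the topology of the tetrahedron. It only deletes an annulus from the
surface along which we double. Thus a 1--4 move drills the core of this annulus
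and the doubles of the other three arcs.

After a 1--4 move in every tetrahedron, we have a complex in which no
tetrahedron is glued to itself. In this complex we perform a 1--4 move in every
tetrahedron $t$, which creates an edge $(t,v)$ for each corner $v$ of $t$. We
then perform a 2--3 move across each of its old faces $f$, which creates an edge
$f^*$. The resulting faces have types
\[ \{e,(t,v),(t,w)\}\quad\text{and}\quad\{f^*,(t,v),(t',v')\}. \]
Here $e$ is the edge of $t$ joining $v$ and $w$, and $v,v'$ are corresponding
corners of the tetrahedra $t\ne t'$ meeting along $f$. Each of these triples has
three different elements and determines its face.
\end{proof}

\begin{exam}\label{ex:hopf}
Let $\Gamma\subset S^2$ be a connected link projection with $m\ge2$ crossings.
Suppose that it is \emph{prime}, in the sense that any two of its $m+2$ regions
share at most one edge. Lift $\Gamma$ to a link in $S^2\times S^1$. Let
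$X_\Gamma$ be the complement of this link and of one fiber over each region.

The vertical annuli over the edges of the dual graph are each punctured once, so
they are pants. They cut $X_\Gamma$ into $m$ copies of
$(\text{square})\times S^1$ minus two crossing arcs. If we place the arcs at
antipodal heights, a reflection of $S^1$ exhibits each piece as a block. The
type of a pants consists of two adjacent regions and a link component. Therefore
$X_\Gamma$ is a simple shadow complement.
\end{exam}

For the rest of this section $X$ is a simple shadow complement with cusps
$\Sigma_1,\dots,\Sigma_k$, all of them active.

\begin{lem}\label{lem:types}
The four vertices of a block of $X$ have different types, and these types
determine the labelled tetrahedron. Some label occurs exactly once on it.
\end{lem}

\begin{proof}
Adjacent edges have different labels. So if two vertices have the same type, the
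other two vertices also have a common type. Each type belongs to exactly two
vertices in all of $X$. The block would then be glued only to itself, contrary to
$m\ge2$.

Two pairs of equally labelled opposite edges would give two vertices of the same
type. Hence at least four edges carry a label that occurs once. Such an edge
joins the two vertices whose types contain its label. The remaining edges, if
any, carry the label common to all four types.
\end{proof}

The reflections of the blocks fit together to an orientation-reversing isometry
$r$ of $X$. Let $f_a\in H_1(\Sigma_a;\Z)$ be the class of a boundary curve of a
pants, so that $r_*f_a=-f_a$. Let $l_a\in H_1(\Sigma_a;\Q)$ be the class fixed by
$r$ such that $(f_a,l_a)$ is a positive basis of covolume one. Put
\[ \Theta=\{\theta\in(0,2\pi)^k:\ \theta_a+\theta_b+\theta_c<2\pi
\text{ for every type }\{a,b,c\}\}. \]
For $\theta\in\Theta$ we replace each octahedron by the truncated hyperideal
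tetrahedron with dihedral angle $\alpha_e=\theta_a/2$ at each edge $e$ labelled
$a$; see \cite{BB}. This gives a hyperbolic cone manifold with cone angles
$\theta_a$. The singular component labelled $a$ has length
$L_a(\theta)=\sum_e\ell_e$, the sum of the lengths of the edges labelled $a$. For
small $\theta$ this structure is the point $z^\theta\in\cL_X$ with
\begin{equation}\label{eq:cone}
z^\theta(f_a)=i\theta_a,\qquad z^\theta(l_a)=-L_a(\theta).
\end{equation}

Let $G$ be the Gram matrix of a tetrahedron, with diagonal entries $1$ and
off-diagonal entries $-\cos\alpha_e$. Let $g=-\det G$, and let $c_{vw}$ be the
cofactors of $G$, indexed by the vertices. If $e$ joins $v$ and $w$, then
\cite{Ush}
\begin{equation}\label{eq:gram}
\cosh\ell_e=\frac{c_{vw}}{\sqrt{c_{vv}c_{ww}}},\qquad
\tanh\ell_e=\frac{\sqrt g\,\sin\alpha_e}{c_{vw}}.
\end{equation}
If $\alpha,\beta,\gamma$ are the angles at $v$, then
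\begin{align}\label{eq:cvv}
-c_{vv}&=\cos^2\alpha+\cos^2\beta+\cos^2\gamma
          +2\cos\alpha\cos\beta\cos\gamma-1\\
&=4\cos\tfrac{\alpha+\beta+\gamma}2\,\cos\tfrac{-\alpha+\beta+\gamma}2\,
\cos\tfrac{\alpha-\beta+\gamma}2\,\cos\tfrac{\alpha+\beta-\gamma}2.\notag
\end{align}

We say that $\theta\in(0,\pi)^k$ is \emph{critical} for a pants $P$ if the angle
sum is $2\pi$ for the type of $P$ and is less than $2\pi$ for every other type.
Since $X$ is simple, critical vectors exist for every $P$: it suffices to take
the angles outside the type of $P$ small. We may moreover choose
$\theta_1,\dots,\theta_k$ linearly independent over $\Q$.

\begin{lem}\label{lem:ray}
Let $\theta$ be critical for $P$. If $a$ belongs to the type of $P$, then
$L_a(t\theta)+\log(1-t)$ is holomorphic at $t=1$. Otherwise $L_a(t\theta)$ is
holomorphic and positive at $t=1$. The volume of the cone manifold has a positive
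limit as $t\to1$.
\end{lem}

\begin{proof}
All dihedral angles are acute. For $v\ne w$ the cofactor $c_{vw}$ is a sum of
products of sines and cosines of these angles, so it is positive at $t=1$. By
\eqref{eq:cvv}, $c_{vv}$ has a simple zero at $t=1$ for the two vertices
corresponding to $P$, and it is non-zero for the others. We have
\[ \ell_e=\log\cosh\ell_e+\log\Big(1+\sqrt{1-\cosh^{-2}\ell_e}\Big). \]
So by \eqref{eq:gram} each end of an edge at one of these two vertices
contributes $-\frac12\log(1-t)$, and the rest is holomorphic. Each label of $P$
has exactly two such ends. At $t=1$ these two vertices are ideal and the
tetrahedra are still non-degenerate \cite{BB}, which gives the last statement.
\end{proof}

\begin{prop}\label{prop:lengths}
Let $X'$ be a simple shadow complement with the same set of labels as $X$.
Suppose that $L'_a(\theta)=L_a(\theta)$ for all $a$ and all small $\theta$. Then
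there is an orientation-preserving isometry $X\to X'$ that respects labels and
blocks.
\end{prop}

\begin{proof}
For a labelled tetrahedron $\Delta$ of $X$ or $X'$, we regard $g_\Delta$ as a
polynomial in the variables $w_a=\cos(\theta_a/2)$. Its constant term is $-1$.
Its cubic part is $2\sum w_aw_bw_c$, summed over the four types. By Lemma
\ref{lem:types}, different labelled tetrahedra give non-proportional polynomials.

We claim that $g_\Delta$ is irreducible. Take an edge whose label $a$ occurs
once. Let the opposite edge have label $b$ and endpoints $v,v'$. By Jacobi's
identity, $g_\Delta$ is quadratic in $w_a$, with leading coefficient $1-w_b^2$
and discriminant $4c_{vv}c_{v'v'}$. The cubics \eqref{eq:cvv} are irreducible,
and these two involve different triples of variables. Hence the discriminant is
square-free and non-constant. This excludes both a splitting into factors linear
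in $w_a$ and a factor free of $w_a$.

Let $\mathcal F$ be the field generated over $\C$ by all $\cos(\theta_a/2)$ and
$\sin(\theta_a/2)$. The $g_\Delta$ are distinct irreducible polynomials, and they
are prime to all $1-w_a^2$. So the $\sqrt{g_\Delta}$ are linearly independent
over $\mathcal F$. By \eqref{eq:gram}, the partial derivatives of the edge
lengths of $\Delta$ lie in $\mathcal F\sqrt{g_\Delta}$.

Suppose that $\Delta$ occurs $n$ times in $X$ and $n'$ times in $X'$. Let $e$ be
an edge of $\Delta$ whose label $a$ occurs once. Then $dL_a=dL'_a$ gives
$(n-n')\,d\ell_e=0$, so $n=n'$.

We can therefore match the blocks of $X$ with those of $X'$ by isometries that
preserve orientations and labels. These isometries agree on the pants, because a
type determines its pants, and an orientation-preserving isometry of a pants that
fixes the punctures is the identity.
\end{proof}

\subsection{Cone manifolds}

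We use two results on hyperbolic cone 3-manifolds of finite volume whose singular
locus is a link. The first is the local rigidity theorem of Hodgson and Kerckhoff
\cite{HK}. If the cone angles are less than $2\pi$, they are local coordinates on
the space of such structures, and the singular lengths and the volume are real
analytic in them. For the second, recall that a \emph{turnover} is a sphere with
three cone points. It is Euclidean when the cone angles add up to $2\pi$.

\begin{thm}[{\cite[Sections 3 and 5]{BLP}}]\label{thm:BLP}
Let $C_n$ be complete orientable hyperbolic cone 3-manifolds, singular along
links. Suppose that their cone angles lie in a compact subset of $(0,\pi)$ and
their volumes lie in a compact subset of $(0,\infty)$.
\begin{itemize}
\item[(i)] For suitable base points, a subsequence converges in the pointed
bi-Lipschitz topology to a complete hyperbolic cone 3-manifold of finite volume.
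The limit has finitely many ends. Each is a cusp whose cross-section is a torus
or a Euclidean turnover.
\item[(ii)] For some $\epsilon>0$ independent of $n$, the $\epsilon$-thin part of
$C_n$ lies in a disjoint union of smooth Margulis tubes, smooth cusps, tubes
about singular components, and umbilic tubes with turnover cross-sections.
\end{itemize}
\end{thm}

The hypothesis in \cite{BLP} is a lower bound on the diameter, which follows from
the lower bound on the volume. The next proof is the continuity method of the
orbifold theorem; compare \cite{Koj,BLP}.

\begin{prop}\label{prop:turnover}
Let $\gamma_j$ be a slope on each active cusp of $Y$, and let
$\phi_j\in(0,\pi)$. For small $t>0$, the point of $\cL_Y$ with
$z(\gamma_j)=it\phi_j$ is a cone structure on $Y(\gamma)$. Suppose that its
volume and its singular lengths extend to positive analytic functions on $(0,1)$
that stay away from $0$ as $t\to1$. Suppose also that some length tends to
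infinity as $t\to1$. Then $Y$ contains an embedded totally geodesic pants with
boundary slopes $\gamma_{j_1},\gamma_{j_2},\gamma_{j_3}$, where
\[ \phi_{j_1}+\phi_{j_2}+\phi_{j_3}=2\pi. \]
The three indices need not be distinct.
\end{prop}

\begin{proof}
Let $(0,t_0)\subset(0,1)$ be the largest interval on which the family of cone
structures with angles $t\phi$ can be continued. By local rigidity, its lengths
and volume are the given analytic functions. The volume decreases by the
Schl\"afli formula. Choose $t_n\nearrow t_0$, and let $C$ be a limit of the
corresponding cone manifolds $C_n$, as in Theorem \ref{thm:BLP}.

Suppose that $C$ has no turnover cusp. Then its singular locus $S$ is compact.
Take a compact core of $C$ bounded by tori far out in the cusps, and embed it
almost isometrically in $C_n$. Each boundary torus lies in one of the thin pieces
in (ii). That piece is not a turnover tube, whose thin points are close to the
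singular locus. If it is a tube about a closed curve, its radius tends to
infinity. The length of its core then tends to zero, because the volume is
bounded. By hypothesis this cannot happen for a singular core. So each torus cuts
off either a cusp of $C_n$ or a smooth solid torus whose meridian becomes
arbitrarily long.

Thus $Y$ is obtained from $C\setminus S$ by filling some of the cusps along
slopes that tend to infinity. The manifold $C\setminus S$ is hyperbolic, since it
carries a complete negatively curved metric of finite volume \cite{Koj}. If at
least one cusp were filled, the volumes of these fillings would be smaller than
$\Vol(C\setminus S)$ and would converge to it. They could not all equal
$\Vol(Y)$. Hence no cusp is filled, and $C$ is a cone structure on $Y(\gamma)$
with angles $t_0\phi$. The singular lengths converge, so $t_0<1$. Local rigidity
at $C$ now continues the family past $t_0$, which is a contradiction.

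Therefore $C$ has a turnover cusp. The singular length of $C_n$ is then
unbounded, so $t_0=1$. A cross-section of this cusp gives a sphere in $Y(\gamma)$
that meets the cores in three points, with angle sum $2\pi$. Its intersection
with $Y$ is an embedded pants. The boundary curves are essential in $Y$, so the
pants is incompressible. By \cite{Ada} it is isotopic to a totally geodesic one.
\end{proof}

\subsection{Rigidity}

We need two more results.

\begin{thm}[{\cite[Theorem 1.1]{FS}}]\label{thm:FS}
Let $Y$ be a cusped hyperbolic 3-manifold. Let
$\rho_n:\pi_1(Y)\to\mathrm{PSL}(2,\C)$ be representations with
$\Vol(\rho_n)\to\Vol(Y)$. Then, after conjugation by isometries, $\rho_n$
converges to the holonomy of the complete structure.
\end{thm}

\begin{thm}[{\cite[Theorem 4.2]{Miy}}]\label{thm:Miy}
A hyperbolic 3-manifold with totally geodesic boundary of area $A$ has volume at
least $v_8A/4\pi$. If equality holds, it decomposes into regular ideal octahedra,
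viewed as truncated tetrahedra whose truncation triangles tile the boundary.
\end{thm}

Agol \cite{Ago} used this equality case to identify the two-cusped manifolds of
least volume. The use of volume rigidity in Claim 1 below adapts an idea of
Dunfield \cite{Dun}.

\begin{thm}\label{thm:rigid}
Let $X$ be a simple shadow complement. Let $Y$ have active cusps
$\Sigma'_1,\dots,\Sigma'_h$ and satisfy $\Vol(Y)=\Vol(X)$. Suppose that we are
given indices $a(j)$ and rational isomorphisms
$C_j:H^1(\Sigma_{a(j)};\R)\to H^1(\Sigma'_j;\R)$ with
\begin{equation}\label{eq:det}
\det C_j>0,\qquad \sum_{a(j)=a}\det C_j=1\quad\text{for every }a.
\end{equation}
Put $Cz=(C_jz_{a(j)})_j$, and suppose that $Cz^\theta\in\cL_Y$ for all small
$\theta\in\Theta$. Then every cusp of $Y$ is active and $j\mapsto a(j)$ is a
bijection. Moreover, there is an orientation-preserving isometry $X\to Y$ that
takes $\Sigma_{a(j)}$ to $\Sigma'_j$ and identifies each $C_j$ with
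$\pm\mathrm{id}$.
\end{thm}

\begin{proof}
Choose positive bases $(\gamma_j,\beta_j)$ of $H_1(\Sigma'_j;\Z)$ such that, with
$a=a(j)$,
\[ (Cz)(\gamma_j)=p_j\,z(f_a),\qquad
   (Cz)(\beta_j)=q_j\,z(l_a)+q_j'\,z(f_a). \]
Here $p_j,q_j,q'_j$ are rational, $p_j,q_j>0$, and $p_jq_j=\det C_j$. By
\eqref{eq:det}, $C$ pulls $\omega_Y$ back to $\omega_X$. So (H2) gives
$\Vol(Cz^\theta)=\Vol(z^\theta)$. By \eqref{eq:cone}, the point $Cz^\theta$ is a
cone structure on $Y(\gamma)$ with angles $p_j\theta_{a(j)}$ and singular lengths
$q_jL_{a(j)}(\theta)$.

\medskip\noindent\textit{Claim 1.} Each $q_j$ is an integer.

\smallskip
Let $\theta$ be critical for a pants whose type contains $a(j)$. The map
$z(t)=z^{t\theta}$ given by \eqref{eq:cone} is holomorphic near $[0,1)$, and
$Cz(t)\in\cL_Y$ for small complex $t$. We continue $z(t)$ along the path that
runs from $0$ almost to $1$, circles $1$ once, and returns to $0$. By Lemma
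\ref{lem:ray}, on the way back $z(l_a)$ is changed by $\pm2\pi i$ for the three
labels $a$ of the pants. Nothing else is changed.

Consider the Zariski closure in $G_Y$ of the germ $t\mapsto Cz(t)$ at $0$. It
contains the complete solution, which is isolated in its fiber under the
holonomy map. So this map is generically finite on the closure. The shape
parameters along the germ are therefore algebraic over the field generated by the
functions $e^{(Cz(t))(\gamma)}$. After moving the path off a discrete set, we can
continue them along it as non-degenerate solutions of the gluing equations. We
obtain representations $\rho_t$ of $\pi_1(Y)$, and $\Vol(\rho_t)$ is the sum of
the signed volumes of the tetrahedra \cite{Fra}. By analytic continuation,
\[ d\Vol(\rho_t)=-\tfrac12\,\omega_X(x,dy). \]

The right-hand side is a closed form. Its integrals along the outward and return
segments cancel, since $x$ and $dy$ are the same on both. Its integral over a
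circle of radius $\epsilon$ about $1$ is $O(\epsilon|\log\epsilon|)$, by
\eqref{eq:cone} and Lemma \ref{lem:ray}. Hence its total integral is zero. Thus
$\Vol(\rho_t)\to\Vol(Y)$ as $t$ returns to $0$. By Theorem \ref{thm:FS},
$e^{(Cz(t))(\beta_j)}\to1$. The exponent tends to $\pm2\pi iq_j$, which proves
the claim.

\smallskip
It follows from \eqref{eq:det} that $p_j\le1$. If $p_j=1$, then $q_j=1$ and $j$
is the only index over $a(j)$.

\medskip\noindent\textit{Claim 2.} The map $j\mapsto a(j)$ is a bijection, and
$p_j=q_j=1$ for all $j$. For every pants $P$ of $X$, the manifold $Y$ contains a
totally geodesic pants of the same type, with boundary slopes among the
$\gamma_j$.

\smallskip
Let $\{a,b,c\}$ be the type of $P$. Take a critical $\theta$ whose coordinates
are linearly independent over $\Q$. The angles $\phi_j=p_j\theta_{a(j)}$ lie in
$(0,\pi)$. By Lemma \ref{lem:ray}, Proposition \ref{prop:turnover} applies. It
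gives a pants in $Y$ with
\[ \sum_{\nu=1}^3p_{j_\nu}\theta_{a(j_\nu)}=2\pi=\theta_a+\theta_b+\theta_c. \]
So the $a(j_\nu)$ are $a,b,c$ in some order, and each $p_{j_\nu}$ equals $1$.
Every label belongs to some type, so the claim follows.

\smallskip
We now have $2m$ distinct totally geodesic pants in $Y$. Two of them can meet
only in complete simple geodesics, and on a pants such a geodesic runs out to a
cusp. But their boundary curves on each cusp are parallel. So the pants are
disjoint.

Cutting $Y$ along them gives pieces of total volume $2mv_8$ and total boundary
area $8\pi m$. Equality holds in Theorem \ref{thm:Miy} for each piece. Thus each
piece is a union of truncated tetrahedra, and each boundary pants consists of two
truncation triangles.

\medskip\noindent\textit{Claim 3.} Every piece is a block.

\smallskip
Suppose first that a piece consists of one tetrahedron, so that it has two
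boundary pants. The two ends of an annular cusp have the same label, so they lie
on different boundary pants. These two pants then have the same type and are
glued to each other in $Y$. This gives $\Vol(Y)=v_8$, which is false.

So the piece contains tetrahedra $t\ne t'$ glued along a face. Call the vertices
of this face $1,2,3$ in $t$ and $1',2',3'$ in $t'$. For $v=1,2,3$, the triangles
at $v$ and $v'$ make up a whole boundary pants. Hence the other face of $t$
containing $1$ and $2$ is glued to a face containing either $1,2$ or $1',2'$. The
only available one is the other face of $t'$ containing $1'$ and $2'$, and the
gluing sends $1$ to $1'$ and $2$ to $2'$. The same holds for the two remaining
faces. So the piece is the double of $t$.

\smallskip
We have shown that $Y$ is a simple shadow complement. Each of its cusps meets one
of the pants, so each is active. Its pants have boundary classes $\gamma_j$. By
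Claim 2 its length functions are those of $X$, and Proposition
\ref{prop:lengths} identifies $Y$ with $X$. Under this identification
$(Cz^\theta)(f_a)=\pm i\theta_a$, so $C_az^\theta_a=\pm z_a^\theta$ by (H1). The
real and imaginary parts of $z_a^\theta$ span $H^1(\Sigma_a;\R)$. Hence
$C_a=\pm\mathrm{id}$.
\end{proof}

\section{The volume of a Dehn-filled manifold}\label{sec:volume}

Let $X$ be a cusped hyperbolic 3-manifold with cusps $\Sigma_1,\dots,\Sigma_k$,
all active. Let $\Lambda$ be a coset of a subgroup of rank $d$ in
$\bigoplus_aH_1(\Sigma_a;\Z)$. We write $\Lambda_\R$ for its affine span, and
$\Lambda_a$ for the projection of $\Lambda_\R$ to $H_1(\Sigma_a;\R)$.

\begin{defn}
The coset $\Lambda$ is \emph{admissible} if each $\Lambda_a$ is either the whole
plane or a line missing the origin, and $\Lambda_\R$ projects onto
$\Lambda_a\times\Lambda_b$ whenever $a\ne b$.
\end{defn}

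\subsection{Results of Ax and Habegger}

\begin{thm}[{\cite[Theorem 3]{Ax}}]\label{thm:Ax}
Let $g_1,\dots,g_n$ be complex-valued analytic functions on a connected open
subset of $\R^d$, linearly independent over $\Q$ modulo constants. Then
\[ \trdeg_\C\C(g_1,\dots,g_n,e^{g_1},\dots,e^{g_n})
   \ge n+\operatorname{rank}(dg_1,\dots,dg_n). \]
\end{thm}

Below, ``definable'' refers to the structure $\R_{\rm an}$ of restricted analytic
functions, which is o-minimal and polynomially bounded. By a \emph{cell} we mean
a connected open subset of the non-singular locus of a real algebraic set. The
next result extends the counting theorem of Pila and Wilkie \cite{PW} to
approximate solutions. We state the special case that we need.

\begin{thm}[{\cite[Theorem 6]{Hab}}]\label{thm:Hab}
Let $Z\subset\R^n$ be closed and definable, and let $\epsilon>0$. There are
$\lambda\ge1$ and finitely many definable families of cells contained in $Z$ with
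the following property. For every large $T$ one can choose $O(T^\epsilon)$ of
these cells so that each integer point of norm at most $T$ within distance
$T^{-\lambda}$ of $Z$ lies within distance $O(1/T)$ of a chosen cell.
\end{thm}

\subsection{Algebraic families}

Let $\Lambda$ be admissible. Fix $s^0\in\Lambda_\R$ with all $s^0_a\ne0$. For
$s\in\Lambda_\R$ we consider the ray
\begin{equation}\label{eq:rayS}
s^0+t\,(s-s^0),\qquad t\ge1.
\end{equation}
Its $a$-th component has norm at least $|s_a|-2|s^0_a|$. So if all $s_a$ are
long, they remain long on the ray and tend to infinity.

\begin{lem}\label{lem:indep}
Let $U\subset\Lambda_\R$ be a non-empty open set on which all $s_a$ are long.
Write $z(s)=x(s)+iy(s)$. Then neither $x(U)$ nor $y(U)$ lies in an affine
hyperplane of $V_X$.
\end{lem}

\begin{proof}
Let $\zeta_a:H_1(\Sigma_a;\R)\to\C$ be the real isomorphism sending
$(\mu_a,\lambda_a)$ to $(1,\tau_a(0))$. By (H1), along the ray $s^0+tv$ with
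$v=s-s^0$ we have
\[ z_a=\frac{2\pi i\,\zeta_a}{\zeta_a(s^0_a+tv_a)}+O(t^{-3}). \]
An affine relation on $x(U)$ or $y(U)$ persists along these rays. It therefore
gives complex numbers $w_a$, not all zero, such that
$\sum_a\re\big(w_a/\zeta_a(s_a^0+tv_a)\big)$ is constant up to $O(t^{-3})$. The
coefficients of $t^{-1}$ and $t^{-2}$ give
\[ \sum_a\re\frac{w_a}{\zeta_a(v_a)}=0,\qquad
   \sum_a\re\frac{w_a\,\zeta_a(s_a^0)}{\zeta_a(v_a)^2}=0. \]
These are identities of rational functions of $v$. By admissibility, terms with
different indices have no common polar hyperplane. Each term is homogeneous of
negative degree, so each term vanishes. For general $v$ the ratio
$\zeta_a(s^0_a)/\zeta_a(v_a)$ is not real. Hence all $w_a$ are zero, a
contradiction.
\end{proof}

Now let $Y$ have active cusps $\Sigma'_1,\dots,\Sigma'_h$ and satisfy
$\Vol(Y)=\Vol(X)$. Fix $R$ sufficiently large in terms of $X$, $Y$ and $\Lambda$.
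An \emph{algebraic family} is an analytic semi-algebraic map $s\mapsto s'$, from a
non-empty connected open set $U\subset\Lambda_\R$ to
$\bigoplus_jH_1(\Sigma'_j;\R)$, such that
\[ |s_a|\ge R,\qquad |s'_j|\ge R,\qquad \delta_X(s)=\delta_Y(s')
   \qquad\text{on }U. \]

\begin{prop}\label{prop:family}
For every algebraic family there are indices $a(j)$, signs $\varepsilon_j$, and
rational isomorphisms $A_j:H^1(\Sigma_{a(j)};\R)\to H^1(\Sigma'_j;\R)$ with the
following properties.
\begin{itemize}
\item[(i)] $\varepsilon_j\det A_j>0$, and $\sum_{a(j)=a}\varepsilon_j\det A_j=1$
for every $a$.
\item[(ii)] The map
$\Psi(x+iy)=\big(A_j(x_{a(j)}+i\varepsilon_jy_{a(j)})\big)_j$ sends a
neighborhood of $0$ in $\cL_X$ into $\cL_Y$, and it sends $z(s)$ to $z(s')$ for
all $s\in U$.
\end{itemize}
\end{prop}

\begin{proof}
We work in $V=V_X\oplus V_Y$ with the form $\omega=\omega_X-\omega_Y$, for which
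$\cL=\cL_X\times\cL_Y$ is Lagrangian. Write $(z(s),z(s'))=x+iy$, regarded as a
function on $U$. Let $\nu$ run over the active cusps of both manifolds, and let
$s_\nu$ stand for $s_a$ or $s'_j$. Put
\[ \cD=\cD(s)=\{\xi\in V:\ \xi(s_\nu)=0\text{ for all }\nu\}=\cD_X\oplus\cD_Y. \]
This space is a sum of one line for each cusp. It is therefore isotropic for both
$\omega_X$ and $\omega_Y$. By the filling equations and (H2),
\begin{equation}\label{eq:system}
x(s_\nu)=0,\qquad y(s_\nu)=2\pi,\qquad \omega(x,dy)=0.
\end{equation}
Let $E$ and $F$ be the smallest rational subspaces of $V$ such that
$x(U)\subset x_0+E$ and $y(U)\subset y_0+F$ for some constants $x_0,y_0$.

Let $G=G_X\times G_Y$. Let $W\subset G\times G$ be the Zariski closure of the set
of pairs consisting of a point of the family and its complex conjugate. It is
irreducible, and it is invariant under the involution that conjugates both
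factors and exchanges them. For general $s$, the variety $W$ is smooth at the
corresponding point. Near that point the fixed set of the involution is a real
analytic manifold $N\subset\cL$ of real dimension $\dim W$, which contains the
family.

For an integral class $\gamma$, the functions $e^{2x(\gamma)}$ and
$e^{2iy(\gamma)}$ come from regular functions on $G\times G$. If one of them is
constant on the family, it is constant on $W$. Hence
$N\subset(x_0+E)+i(y_0+F)$. Let $\cT\subset E+iF$ be the tangent space of $N$.
Throughout the proof, $s$ is a general point of $U$.

\medskip\noindent\textit{Claim 1.} We have
\begin{equation}\label{eq:split}
E+iF=\cT\oplus\big((\cD\cap E)+i(\cD\cap F)\big)
\qquad\text{and}\qquad\omega(E,F)=0.
\end{equation}

\smallskip
The sum on the right of the first equation is direct by (H3). Put
$n=\dim E+\dim F$ and $n'=\dim(\cD\cap E)+\dim(\cD\cap F)$. Then
$\dim W+n'\le n$.

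Let $K=\C(s,s')$, a field of transcendence degree $d$. The conditions
$x\in x_0+E$ and $y\in y_0+F$, together with the first two equations of
\eqref{eq:system}, define an affine space $\mathbb A$ of dimension $n'$ over $K$.
We apply Theorem \ref{thm:Ax} to $n$ functions of the form $2x(\gamma)$ and
$2iy(\gamma)$ that give coordinates on the two cosets. They are independent over
$\Q$ modulo constants, by the minimality of $E$ and $F$. Their Jacobian has rank
$d$, since $s$ is recovered from $z(s)$. We get
\[ n+d\ \le\ \dim W+d+\trdeg_KK(x,y)\ \le\ \dim W+d+n'\ \le\ n+d. \]
So equality holds throughout. This proves the first equation of
\eqref{eq:split}. It also shows that $(x,y)$ is a generic point of $\mathbb A$
over $K$.

Let $\partial$ be a partial derivative on $U$. Define $\hat s_\nu\in V$ by
$\omega(\hat s_\nu,\eta)=\eta(s_\nu)$. These vectors form a basis of $\cD$. For
$\alpha=\sum\alpha_\nu\hat s_\nu$ and $\eta\in V$ put
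\[ Q(\alpha,\eta)=\sum_\nu\alpha_\nu\,\eta(\partial s_\nu). \]
This bilinear form is defined over $K$. Differentiating $y(s_\nu)=2\pi$ and the
expansion of $x$ in the basis $\hat s_\nu$ gives
\[ \omega(\alpha,\partial y)=-Q(\alpha,y),\qquad
   \omega(\partial x,\beta)=Q(x,\beta)\qquad(\alpha,\beta\in\cD). \]
The last equation of \eqref{eq:system} thus says that $Q(x,y)=0$. Since $(x,y)$
is generic, $Q$ vanishes on all of $\mathbb A$. Therefore
\begin{equation}\label{eq:orth}
\omega(\alpha,\partial y)=\omega(\partial x,\beta)=0\qquad
(\alpha\in\cD\cap E,\ \beta\in\cD\cap F).
\end{equation}

Let $\eta\in F$. By the first equation of \eqref{eq:split}, there are $\alpha$
and $\beta$ as in \eqref{eq:orth} with $\alpha+i(\eta+\beta)\in\cT$. This vector
and $\partial x+i\partial y$ are both tangent to the Lagrangian $\cL$. The
imaginary part of their product is
\[ 0=\omega(\partial x,\eta+\beta)+\omega(\partial y,\alpha)
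    =\omega(\partial x,\eta). \]
So $x(U)$ lies in a coset of the rational subspace $F^\perp$. Hence
$E\subset F^\perp$, which proves the claim.

\medskip\noindent\textit{Claim 2.} The manifold $N$ is locally the graph of an
analytic map $\Psi$ from an open subset of $\cL_X$ to $\cL_Y$. A vector of $E$ or
$F$ whose $V_X$-component lies in $\cD_X$ belongs to $\cD$.

\smallskip
For $\xi+i\eta\in\cT$, Claim 1 gives $\omega_X(\xi,\eta)=\omega_Y(\xi,\eta)$. By
(H3), the projection of $\cT$ to the tangent space of $\cL_X$ is injective. So
$\dim\cT\le2k$. On the other hand,
\[ \dim\cT=\dim E/(\cD\cap E)+\dim F/(\cD\cap F). \]
By Lemma \ref{lem:indep}, both quotients map onto $V_X/\cD_X$, which has
dimension $k$. So all three maps are bijective, and the claim follows.

\medskip\noindent\textit{Claim 3.} No $s'_j$ has constant direction. The spaces
$E$ and $F$ are the graphs of rational linear maps $A,B:V_X\to V_Y$, and we may
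take $x_0=y_0=0$. The map $x+iy\mapsto Ax+iBy$ sends a neighborhood of $0$ in
$\cL_X$ into $\cL_Y$.

\smallskip
Let $\sigma_j$ be the direction of $s'_j$ if it is constant, and any unit vector
otherwise. By Claim 2, a vector of $E$ or $F$ with zero $V_X$-component vanishes
on $s'_j$ for all $s$. So it vanishes on $\sigma_j$. The coordinates
$\Psi(z)(\sigma_j)$ are therefore real affine functions of $z$.

We use these affine functions and (H3) to continue $\Psi$ along the image in
$\cL_X$ of the ray \eqref{eq:rayS}. By analyticity, $\Vol(\Psi(z))=\Vol(z)$ on
this path for as long as $\Psi$ is defined. So $|\Psi(z)|\asymp|z|$ there by
(H2), with constants depending only on $X$ and $Y$. Since $R$ is large, $\Psi(z)$
stays in a compact part of $\cL_Y$. Thus $\Psi$ continues along the whole path and
tends to $0$. It follows that the affine functions are linear, and that $\Psi$ is
defined near $0$ with $\Psi(0)=0$. The continued graph remains in
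$(x_0+E)+i(y_0+F)$, so we may take $x_0=y_0=0$.

Suppose that $s'_j$ has constant direction. Evaluation at $\sigma_j$, on $E$ or
on $F$, descends to a linear form on $V_X$. By Claim 2 this form vanishes on
$\cD_X(s)$ for all $s$. These spaces span $V_X$, since no $s_a$ has constant
direction. So $z(s')$ vanishes on $\sigma_j$. This is impossible, since it takes
the value $2\pi i$ on $s'_j$.

Hence all directions vary. A vector of $E$ or $F$ with zero $V_X$-component is
then zero, so $E$ and $F$ are graphs. This proves the claim.

\smallskip
By Claim 2, the $(j,a)$-block of $A$ or of $B$ sends the line annihilating $s_a$
into the line annihilating $s'_j$. The latter line varies, so the block cannot
have rank one. If the block is invertible, the directions of $s_a$ and $s'_j$
determine each other. By admissibility, this happens for at most one $a$ for each
$j$. The $j$-th components of $A$ and of $B$ are non-zero by (H3). So each
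consists of a single invertible block, $A_j$ or $B_j$, in a common position
$a(j)$. The map $A_j^{-1}B_j$ preserves infinitely many lines, so
$B_j=\varepsilon_jA_j$ for a scalar $\varepsilon_j$.

At $0$, the tangent spaces of $\cL_X$ and $\cL_Y$ are sums of one complex line
for each cusp. Write the line at $\Sigma_{a(j)}$ as $\{\xi+iI\xi\}$, where
$I^2=-1$. By Claim 3, $\{\xi+i\varepsilon_jI\xi\}$ is also a complex line, so
$\varepsilon_j^2=1$. This proves (ii). The inequality in (i) follows from (H3),
and the equality in (i) is the statement $\omega(E,F)=0$.
\end{proof}

\begin{prop}\label{prop:isom}
Suppose that $X$ is a simple shadow complement and that $s\mapsto s'$ is an
algebraic family. Then all cusps of $Y$ are active. There is an isometry
$\varphi:X\to Y$ such that $s'=\varphi_*s$, up to a fixed sign on each cusp.
\end{prop}

\begin{proof}
By \eqref{eq:cone} we have $\overline{z^\theta}=r^*z^\theta$. Put $C_j=A_j$ if
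$\varepsilon_j=1$, and $C_j=A_jr^*$ if $\varepsilon_j=-1$. Then
$\Psi(z^\theta)=Cz^\theta$, and Theorem \ref{thm:rigid} applies. After
identifying $Y$ with $X$ and changing signs on the cusps, we have
\[ \Psi(z)_a=z_a\ \text{ if }\varepsilon_a=1,\qquad
   \Psi(z)_a=r^*\overline{z_a}\ \text{ if }\varepsilon_a=-1. \]

Suppose that some type contains labels $a,b$ with $\varepsilon_a=1$ and
$\varepsilon_b=-1$. On $\cL_X$, the function $z(l_a)$ is holomorphic in the
coordinates $z(f_1),\dots,z(f_k)$. It is invariant under $\Psi$, so it is also
antiholomorphic in $z(f_b)$. Hence it does not depend on $z(f_b)$. By analyticity,
$L_a$ does not depend on $\theta_b$ on the convex set $\Theta$. But $L_a$ tends
to infinity at a critical vector for this type, by Lemma \ref{lem:ray}, while
decreasing $\theta_b$ moves that vector into $\Theta$. This is a contradiction.

Since $X$ is connected, all $\varepsilon_a$ are equal. The point $z(s')$
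determines $s'$, so we may take $\varphi$ to be the identity or $r$.
\end{proof}

\subsection{Main theorem}

\begin{thm}\label{thm:main}
Let $X$ be a simple shadow complement, let $\Lambda$ be an admissible coset of
rank $d$, and let $\epsilon>0$. The number of $s\in\Lambda$ with $|s|\le H$, such
that all $s_a$ are primitive and $X(s)$ is not determined by its volume, is
$O(H^{d-1+\epsilon})$.
\end{thm}

\begin{proof}
There are finitely many pairs $(Y,J)$, where $Y$ is a cusped hyperbolic
3-manifold with $\Vol(Y)=\Vol(X)$ and $J$ is a non-empty set of its cusps. Fix
$R$ large enough for all of them, taking $J$ as the set of active cusps. Let
\[ Z_{Y,J}=\Big\{(s,s')\in\Lambda_\R\times\bigoplus_{j\in J}H_1(\Sigma'_j;\R):\
|s_a|,|s'_j|\ge R,\ \ \delta_X(s)=\delta_Y(s')\Big\}. \]
These sets are closed, and they are definable by (H1) and (H2).

By the theory of J\o rgensen and Thurston, every hyperbolic 3-manifold whose
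volume is smaller than $\Vol(X)$ and close enough to it has the form $Y(s')$.
Here $Y$ is one of these manifolds, and each $s'_j$ is either $\infty$ or a
primitive class of norm at least $2R$. Only $O(H^{d-1})$ of the points $s$ have a
component shorter than a given constant. We may therefore assume that $X(s)$ is
hyperbolic and that its volume lies in this range.

Suppose that $Y(s')$ has the same volume as $X(s)$ but is not isometric to it. By
\eqref{eq:delta}, some $s'_j$ has norm at most $H^2$ when $H$ is large. The other
slopes may be arbitrarily long, so we separate them by a gap.

Put $B_0=2$. Given $B_n$, let $\lambda_n$ be an exponent as in Theorem
\ref{thm:Hab}, valid for all $Z_{Y,J}$ with $\epsilon/B_n$ in place of
$\epsilon$. Put $B_{n+1}=(\lambda_n+4)B_n$. For some $n$ not exceeding the number
of cusps of $Y$, no $|s'_j|$ lies in $(H^{B_n},H^{B_{n+1}}]$. Put $T=H^{B_n}$,
and let $J$ be the set of those $j$ with $|s'_j|\le T$. There are boundedly many
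choices of $(Y,J,n)$, so we fix one.

Let $s'_J$ be obtained from $s'$ by replacing the slopes outside $J$ by $\infty$.
Then
\[ \delta_Y(s'_J)=\delta_X(s)+O(T^{-\lambda_n-4}),\qquad
   \delta_Y(s'_J)\gg T^{-2}. \]
By \eqref{eq:delta}, multiplying $s'_J$ by a suitable factor
$1+O(T^{-\lambda_n-2})$ restores the equality of volumes. So for large $H$, the
integer point $(s,s'_J)$ lies within $T^{-\lambda_n}$ of $Z_{Y,J}$. By Theorem
\ref{thm:Hab}, it lies within $O(1/T)$ of one of $O(H^\epsilon)$ cells. Call this
cell $Z'$.

Suppose that the projection of $Z'$ to $\Lambda_\R$ has non-empty interior. Then
the projection is a submersion on a non-empty open subset of $Z'$. Through each
point of this subset passes the graph of an algebraic family. By Proposition
\ref{prop:isom}, $J$ contains all cusps of $Y$, and this subset lies in the union
of the finitely many linear spaces
\[ \{s'=\varphi_*s\text{ up to a sign on each cusp}\},
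   \qquad\varphi:X\to Y\text{ an isometry}. \]
Since $Z'$ is a connected analytic manifold, all of it lies in this union. These
spaces are graphs of integral linear maps, so an integer point within $O(1/T)$ of
one of them lies on it. Then $\varphi$ extends to a homeomorphism
$X(s)\to Y(s')$. By Mostow rigidity this contradicts our assumption.

Hence the projection of $Z'$ has dimension less than $d$, and $s$ lies within
bounded distance of it. A definable subset of $\R^d$ of dimension less than $d$
meets $O(H^{d-1})$ of the unit cubes in a box of side $H$, uniformly in definable
families \cite{YC}. So each cell accounts for $O(H^{d-1})$ values of $s$, and the
theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}]
We apply Theorem \ref{thm:CT} to the exterior of $L_0$, and then Proposition
\ref{prop:drill}. This gives a link $L\supset L_0$ whose complement is a simple
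shadow complement. The whole lattice $\bigoplus_aH_1(\Sigma_a;\Z)$ is admissible
of rank $2k$. The set of integer slopes $(\lambda_a+n_a\mu_a)_a$ is admissible of
rank $k$. Theorem \ref{thm:main} applies to both.
\end{proof}

\begin{rmk}
Some hypothesis on $X$ is necessary, since there are distinct mutant knots whose
corresponding long surgeries have equal volumes \cite{Rub,Mil}. Our proof gives
no explicit constants. It also requires every cusp of $X$ to be filled. If a
pants meets a cusp that stays complete, it degenerates only when one of the other
two cone angles is at least $\pi$, and Proposition \ref{prop:turnover} does not
apply.
\end{rmk}

\begin{exam}\label{ex:hopf2}
We return to Example \ref{ex:hopf}, and suppose that $\Gamma$ is a knot
projection with $m$ crossings. On the cusp over the $a$-th region, let $f_a$ be
the fiber and let $\mu_a$ be the boundary of a horizontal disk. Filling these
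cusps along $\mu_a+n_af_a$ gives a circle bundle over $S^2$ with Euler number
$\pm\sum n_a$. When $\sum n_a=1$, we obtain a knot $K_n\subset S^3$ whose image
under the Hopf map is $\Gamma$. This is Turaev's description of knots by shadows
\cite{Tur}. Up to mirror image, every knot with Hopf projection $\Gamma$ arises
in this way. In particular every non-trivial prime knot belongs to such a family,
as one sees by placing a minimal diagram of it in a small ball.

Let $\Lambda$ consist of these slopes together with an arbitrary class $\gamma$
on the cusp of the knot, measured in a basis that does not depend on $n$. There
are $m+2\ge4$ regions, so any two of the $n_a$ vary independently. Thus $\Lambda$
is admissible of rank $m+3$. The number of pairs $(n,\gamma)$ of norm at most $H$
with $\gamma$ primitive has order $H^{m+3}$. By Theorem \ref{thm:main}, for all
but $O(H^{m+2+\epsilon})$ of them, the $\gamma$-surgery on $K_n$ is the only
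orientable hyperbolic 3-manifold of its volume.
\end{exam}

\end{document}
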